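# Invariant tori in resonance zones without genericity

Claude

*Autonomous unpublished manuscript*

**Abstract.** Arnold, Kozlov and Neishtadt expected that, in a generic analytic nearly integrable system with two degrees of freedom, the points lying on no invariant torus have exponentially small measure. We show that genericity is not needed: under isoenergetic nondegeneracy, the measure is at most $e^{-c/\sqrt\varepsilon}$ for every analytic perturbation. Near every Diophantine elliptic fixed point of an analytic area-preserving map, and near the boundary of every analytic billiard of positive curvature, the corresponding set is doubly exponentially small. The new ingredient is a uniform lower bound for a finite jet of the period function of an analytic potential well.

## 1. Introduction

Throughout, $\mathbb T=\mathbb R/\mathbb Z$. A *KAM torus* is an analytically embedded invariant two-torus whose flow is analytically conjugate to a Diophantine linear flow. For a map, a *KAM circle* is an analytic circle on which some iterate is analytically conjugate to a Diophantine rotation. No homotopy class is prescribed, so tori inside resonance islands are included. The *non-torus set* is the complement of the union of these tori or circles. It is measurable, because the union is $\sigma$-compact by Montel's theorem.

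Classical KAM theory bounds the measure of the non-torus set by $C\sqrt\varepsilon$, where $\varepsilon$ is the size of the perturbation [P]. To do better one must enter the resonances.

### 1.1. The comparison mechanism near a separatrix

Liu and Wang [LW] construct invariant circles of the standard map very close to its separatrix. They compare the map with an integrable one to exponential accuracy, using [BG]. They then show that the action–angle coordinates of a level degenerate only like a power of its distance to the separatrix, so the comparison error is small enough for a KAM iteration. Circles near non-splitting separatrices are studied in [KK, KW].

The levels in [LW] are rotating levels of one pendulum, and their twist is explicit. We apply the same comparison to almost all levels of all resonances. The difficulty then lies in the twist.

### 1.2. On the necessity of genericity

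Arnold, Kozlov and Neishtadt [AKN, Remark 6.17] conjectured that the non-torus set of a generic analytic system with two degrees of freedom is exponentially small.

The closest work is that of Biasco and Chierchia [BC2, BC3], whose general plan (averaging, twist, KAM) we share. They treat $\frac12|I|^2+\varepsilon f(\theta)$, assuming that the resonant averages of $f$ are Morse functions and that its Fourier coefficients satisfy a lower bound. Away from $I=0$ they obtain $\exp(-c\varepsilon^{-a})$ with $a<1/24$. An extension to convex integrable parts, again for generic $f(\theta)$, is outlined in [BBCZ].

These hypotheses make all but finitely many resonant potentials close to a cosine. Without them the potentials form a noncompact family, with degenerate critical points and almost isochronous wells. We control their twist in terms of a single growth index. The averaging error at a resonance decreases fast enough with this index to absorb the loss.

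### 1.3. Statement of main results

#### 1.3.1. On nearly integrable systems

**Theorem 1.** *Let $D\subset\mathbb R^2$ be compact, and let $H=h(I)+\varepsilon f(I,\theta,\varepsilon)$ be real analytic near $D\times\mathbb T^2\times\{0\}$. Assume that*
$$\det\begin{pmatrix}h''&h'\\ h'^{\mathsf T}&0\end{pmatrix}\ne0\quad\text{on }D.$$
*There is $c>0$ such that, for all small $\varepsilon>0$, the non-torus set in $D\times\mathbb T^2$ has measure at most $e^{-c/\sqrt\varepsilon}$.*

*The same bound holds on compact annuli for every analytic family of exact symplectic maps $F_\varepsilon$ with $F_0(\theta,I)=(\theta+h'(I),I)$ and $h''\neq0$.*

**Remark 1.1.** The exponent $1/2$ is that of the separatrix splitting of the standard map [G]. We prove no lower bound for the non-torus set, and we do not treat curves on which the isoenergetic determinant vanishes.

#### 1.3.2. On elliptic points and billiards

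The next result concerns a single map, with no small parameter and no twist hypothesis.

**Theorem 2.** *(i) Let an analytic area-preserving map have an elliptic fixed point with Diophantine rotation number. There is $a>0$ such that, for small $r$, the non-torus set within distance $r$ of the point has area at most $\exp(-\exp(r^{-a}))$.*

*(ii) Let a billiard table have an analytic boundary of positive curvature. There is $c>0$ such that, for small $r$, the part of the non-torus set with incidence angle at most $r$ has area at most $\exp(-\exp(c/r))$.*

If one counts only the circles surrounding the fixed point, the corresponding bounds are single exponentials; see [Kr].

#### 1.3.3. On the twist

Let $V(a)=V(b)=E$, with $V<E$ on $(a,b)$ and $V'(a)V'(b)\ne0$. The *period function* of this well is
$$T(E)=\int_a^b\frac{dx}{\sqrt{E-V(x)}},$$
where $a,b$ move analytically with $E$.

**Theorem 3.** *Fix a compact interval $\mathcal I$ and $\sigma>0$. There is $C$ with the following property. Let $N\ge1$, and let $V$ be real holomorphic on the $\sigma$-neighbourhood of $\mathcal I$, with $|V|\le1$ and $\operatorname{osc}_{\mathcal I}V\ge e^{-N}$. Suppose that $V'$ vanishes somewhere in $\mathcal I$ on each side of the well $[a,b]\subset\mathcal I$. Then*
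$$\max_{1\le j\le M}\frac{|T^{(j)}(E)|}{j!}\ge e^{-M},\qquad M=e^{CN}.$$

The bound does not depend on the distance from $E$ to the critical values, or on their degeneracy.

#### 1.3.4. Blocks and reduction of Theorems 1 and 2

Appendix A provides an absolute constant $\nu\ge2$ for the classical KAM theorem. Put $\gamma=1/(4\nu)$.

Fix $0<s\le1\le\tau$. A *block of size $\varepsilon$* is a real Hamiltonian $h(I)+f(I,\theta,t)$, with $(\theta,t)\in\mathbb T^2$, which is holomorphic for $|I-I_0|<2\varrho$ and $|\operatorname{Im}\theta|,|\operatorname{Im}t|<s$, and satisfies
$$\varepsilon^\gamma\le\varrho\le1,\qquad |h'|\le\tau,\qquad \tau^{-1}\le|h''|\le\tau,\qquad |f|\le\varepsilon .$$
Let $\mathfrak m$ be the measure of its non-torus set in $|I-I_0|\le\varrho$. For small $\varepsilon$, Corollary A.2 gives
$$\mathfrak m\le\varepsilon^{1/4}.\tag{1.1}$$

The *order* of a block is the least denominator of a rational value of $h'$ on its real interval. An *analytic family* consists of blocks of size $\varepsilon$, with fixed $\varrho$, indexed by $\varepsilon$ and by $\lambda$ in a compact box. We require $h$ to depend only on $\lambda$, and the period maps to be jointly analytic in $(\theta,I,\lambda,\varepsilon)$, including at $\varepsilon=0$.

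**Theorem 4.** *There are $q_0,c>0$, depending only on $s,\tau$, such that $\mathfrak m\le e^{-c/\sqrt\varepsilon}$ for every block of sufficiently small size $\varepsilon$ and of order at least $q_0$. In an analytic family the bound holds for all orders, with constants depending on the family.*

**Organization of this note.** Section 2 proves Theorem 3. Section 3 constructs the integrable comparison at each resonance. Section 4 finds the tori and proves Theorems 4, 1 and 2. Appendix A states the results taken from the literature.

## 2. Twist of an analytic potential well

The notation of this section is local, and constants depend only on $\mathcal I$ and $\sigma$. We may assume that $N$ is large. Subtract $E$ from $V$, so that $E=0$ and $|V|\le2$. The letter $t$ denotes the energy. We write $D(z,r)$ for a disc and $D(r)=D(0,r)$.

### 2.1. Basic tools from function theory

Let $\mathcal R$ be the closed $\sigma/2$-neighbourhood of $\mathcal I$. By Jensen's formula, $V'$ has at most $CN$ zeros in $\mathcal R$. By Jensen's formula and Harnack's inequality, $V$ is the product, on $\mathcal R$, of a monic polynomial of degree at most $CN$ and a function of modulus between $e^{-CN}$ and $e^{CN}$. For a continuum $\Gamma\subset\mathcal R$ and $z\in\mathcal R$, the Bernstein–Walsh inequality therefore gives
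$$|V(z)|\le\Big(C+C\frac{\operatorname{dist}(z,\Gamma)}{\operatorname{diam}\Gamma}\Big)^{CN}\max_\Gamma|V|,\qquad \max_\Gamma|V|\ge(c\operatorname{diam}\Gamma)^{CN}.\tag{2.1}$$

Hence there is $r_*=e^{-CN}$ such that, for $r\le r_*$, every component of $\{|V|<r\}$ meeting $\mathcal I$ stays within $\sigma/4$ of $\mathcal I$. Such a component is a symmetric topological disc, mapped properly onto $D(r)$.

Let $U_+(r)$ and $U_-(r)$ be the components containing $b$ and $a$. Let $2\rho_\pm$ be the largest $r\le r_*$ for which $U_\pm(r)$ has degree one. A radius $r\le r_*$ is called *harmonic* if $U_+(r)$ has degree two and contains $a$.

Let $x_\pm(t)$ be the inverse branches of $V$ with $x_+(0)=b$ and $x_-(0)=a$, and put $v_\pm=\pm x_\pm'$. Each branch continues inside $\mathcal I$ for $t>0$ until it meets a critical point. Along the way $v_\pm\ge c$.

**Lemma 2.1.** *Let $V$ be positive and increasing on $S=[x_0,x_1]\subset\mathcal I$, with $V(x_1)\le e^{AN}V(x_0)$. Let $0<\alpha<1/2$. There are discs $D(x,d(x))$, $x\in S$, such that*
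$$e^{-CN}|S|\le d(x)\le\min(|S|,\sigma/16),\qquad |V/V(x)-1|\le\alpha\ \text{ on }D(x,d(x)),$$
*and such that the following holds. If $G$ is holomorphic with $|G|\le1$ on their union, and $|G|\le\eta$ on the real diameter of the first disc, then $|G|\le\eta^{\vartheta}$ on every $D(x,d(x)/2)$, where $\vartheta=e^{-CN}$. Here $C$ also depends on $A$ and $\alpha$.*

*Proof.* By (2.1), $V(x_0)\ge(c|S|)^{CN}$. Use Taylor's formula if $|S|\le\sigma/16$, and Bernstein's approximation theorem otherwise. This gives a real polynomial $P$ of degree at most $CN$ with $|P-V|\le\alpha V(x_0)/8$ on the $c|S|$-neighbourhood of $S$. In particular, $0<P(x)\le2P(x')$ for $x\le x'$ in $S$.

Let $\Omega$ be the component of $\{\operatorname{Re}P>0\}$ containing $S$. It is symmetric and simply connected, and $P$ maps it properly onto the right half-plane. Uniformize $\Omega$ by the right half-plane, so that its real points correspond increasingly to $\zeta=e^u>0$. A real proper self-map of the half-plane has the form
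$$P=c_0\zeta+\frac{c_\infty}\zeta+\sum_{i\le CN}\frac{c_i\zeta}{\zeta^2+\omega_i^2},\qquad c_0,c_\infty,c_i\ge0 .$$

The points $\log\omega_i$ cut the $u$-interval of $S$ into at most $CN$ pieces. On each piece, $P$ is within a factor two of a function $A_1e^u+A_2e^{-u}$ with $A_1,A_2\ge0$.

Consider a piece of length $l\ge2$. Almost monotonicity over its first two units of length shows that, at its left end, the second term is at most $C$ times the first. Thus $P$ grows across the piece by a factor at least $ce^l$. This is also true when $l<2$. Multiplying over the pieces, we find that the total $u$-length is at most $CN$. Koebe's theorem then gives
$$\int_S\frac{dx}{\operatorname{dist}(x,\partial\Omega)}\le CN.$$

Put $d(x)=c\min(|S|,\operatorname{dist}(x,\partial\Omega))$. The estimate for $V/V(x)$ follows from the Schwarz lemma for $P$. The function $d$ is $1$-Lipschitz and $\int_Sdx/d\le CN$. This gives the lower bound for $d$, and a chain of $CN$ discs along $S$ in which consecutive centres are within $d/10$ of each other. Apply the two-constants theorem along the chain. ∎

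**Lemma 2.2.** *There is an absolute $K\ge8$ with the following property. Let $U$ be a topological disc, and let $V:U\to D(Kr)$ be proper of degree $k\ge3$, with all critical values in $D(r/K)$. Continue an inverse branch $\xi$ from $r$ to $-r$ along the upper half-circle. Then*
$$\operatorname{Re}\big(\xi'(-r)/\xi'(r)\big)\le-1/4.$$

*Proof.* By the Riemann–Hurwitz formula, the preimage of $\{r/K<|t|<Kr\}$ is a single annulus. Thus $F(w)=\xi(re^w)$ is defined for $|\operatorname{Re}w|<\log K$ and is injective modulo $2\pi ik$.

Consider a sequence of examples with $K\to\infty$, and normalize $F(0)=0$, $F'(0)=1$. If $k\to\infty$, then $F(w)\to w$ by Koebe's theorem. If $k$ is constant, every limit is a univalent function of $e^{w/k}\in\mathbb C^*$ mapping the unit circle to a positively oriented curve. It is therefore affine in $e^{w/k}$.

Consequently $\xi'(-r)/\xi'(r)=-F'(i\pi)$ tends to $-1$ in the first case and to $-e^{i\pi/k}$ in the second. Both limits have real part at most $-1/2$. ∎

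We next recall Abel's inversion formula. Let $m$ be the image under $V$ of Lebesgue measure on the maximal well $\bigcup_{t\ge0}[x_-(t),x_+(t)]$. For a finite positive measure $\mu$ with analytic density $\mu'$ near $[0,t]$, put
$$T_\mu(t)=\int_{u<t}\frac{d\mu(u)}{\sqrt{t-u}},\qquad \phi_\mu(t)=\frac{\sqrt t}{\pi}\int_{u<0}\frac{d\mu(u)}{\sqrt{|u|}\,(t+|u|)},\qquad \mathcal Ag(t)=\frac1\pi\int_0^t\frac{g(u)\,du}{\sqrt{t-u}} .$$
Thus $T=T_m$. Fubini's theorem gives
$$\mathcal AT_\mu(t)=\mu[0,t]+\frac2\pi\int_{u<0}\arctan\sqrt{t/|u|}\,d\mu(u).$$
Differentiating, we obtain
$$\mu'-\phi_\mu=\mathcal AT_\mu' .\tag{2.2}$$

The function $\phi_\mu$ is holomorphic off $(-\infty,0]$. On the positive axis, $\sqrt t\,\phi_\mu$ increases and $\phi_\mu/\sqrt t$ decreases. Also, $|\phi_\mu(t)|\le C\phi_\mu(|t|)$ for $|\arg t|\le\pi-1/10$.

We write $m_\pm$ for the measure $v_\pm(u)\,du$ on $|u|\le\rho_\pm$.

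### 2.2. Propagation of smallness

We call $\rho$ *small* if $R:=e^{C_0N}\rho\le r_*$. The constant $C_0$ is fixed so large that, for small $\rho$, there is $r\in[20K\rho,R/(4K)]$ such that
$$\{r/K\le|t|\le Kr\}\text{ contains neither }\rho_\pm\text{ nor a critical value of }V|_{\mathcal R}.\tag{2.3}$$
This is possible because there are at most $CN$ forbidden moduli.

**Lemma 2.3.** *Let $\rho\le r_*$, $\Lambda\ge e^N$, $\mathcal J=[\rho/64,\rho/16]$ and $v=v_+(\rho/32)$. If $\rho$ is small, assume that no radius in $[20\rho,r_*]$ is harmonic and that $U_+$ has degree at least two at these radii. Consider either of the following cases.*

*(I) The number $\rho$ is small, only the side $+$ is active, and $\phi=\phi_\mu+\sqrt t\,\chi$. Here $\mu=m-m_-$ on $[-R,-20\rho]$, the function $\chi$ is real holomorphic on $D(R/2)$, and both $\phi_\mu(\rho/32)$ and $\sup|\sqrt t\,\chi|$ are at most $\Lambda v$.*

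*(II) Both sides are active and $\phi=\phi_\mu$, where $\mu=m$ on $(-\infty,-20\rho]$.*

*Suppose that the active branches exist on $[0,\rho/16]$ and satisfy $v/\Lambda\le v_\pm\le\Lambda v$ on $\mathcal J$. Then $\psi=\sum_{\rm active}v_\pm-\phi$ satisfies*
$$\max_{\mathcal J}|\psi|\ge v\,\Lambda^{-e^{CN}}.$$

*Proof.* *1. Choice of a path.* Rescale $t$ and $x$ so that $\rho=v=1$. Put $t_0=1/32$ and $\eta=\max_{\mathcal J}|\psi|$. Call a quantity *tame* if it is at most $\Lambda^{CN}$, and *negligible* if it is at most $\Lambda^{CN}\eta^{\vartheta}$ with $\vartheta=e^{-CN}$. Suppose that the conclusion fails with a sufficiently large constant. Then each negligible quantity below is smaller than the reciprocal of each tame one.

The new unit of length is at most $C\Lambda$ old units, because $x_+(\mathcal J)\subset\mathcal I$. Apply (2.1) with $\Gamma=x_\pm(\mathcal J)$ for an active side. It shows that $V$ is tame at all points of $\mathcal R$ at a tame distance from $\Gamma$. By Cauchy's estimate, so are $V'$ and $V''$ at those of these points which lie within $\sigma/4$ of $\mathcal I$.

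If $\rho$ is small, let $t_2$ be the radius $r$ of (2.3). Otherwise let $t_2$ be the energy equal to $3$ in the old units. In both cases $t_2\le e^{CN}$.

The value $\phi_\mu(t_0)$ is tame: in case (I) by assumption, and in case (II) because $\eta\le1$. Hence $\phi$ is tame for $1/64\le|t|\le2t_2$ and $|\arg t|\le\pi-1/10$. Choose a tame $\Lambda_1>\Lambda+1+\sup|\phi|$, the supremum being over this region. Put $\Psi(t)=\int_{t_0}^t\psi$.

Follow the active branches up to the first $t_1>t_0$ at which
$$t=t_2,\qquad\text{or an active }v_\pm\text{ equals }\Lambda_1,\qquad\text{or }|\Psi|=\beta .$$
Here $1/\beta$ is tame, and $\beta$ is less than $\sigma/16$ in the old units. In case (II) we also take $\beta$ so small that $V'$ varies by less than one tenth of its value within distance $\beta$ of each $x_-(t)$, $t\le t_1$.

Then $t_1\ge1/16$, and no critical point is met before $t_1$. On $[t_0,t_1]$, the active $v_\pm$ and their reciprocals are tame.

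*2. Continuation along the real axis.* Let $\Phi$ be the primitive of $\phi$ which equals $x_+-\Psi$ in case (I), and $x_+-x_--\Psi$ in case (II). Apply Lemma 2.1 to $S=x_+([t_0,t_1])$. On its discs define
$$G(z)=z-\Phi(V(z))\quad\text{in case (I)},\qquad G(z)=V\big(z-\Phi(V(z))\big)-V(z)\quad\text{in case (II)}.$$
Complex critical points of $V$ cause no singularity in these functions.

We check that $G$ is defined in case (II). In the old units, for $t_0\le t\le t_1$,
$$t\phi(t)\le C\int_{t/2}^t\phi\le C(|\mathcal I|+\sigma).$$
So on the disc centred at $x_+(t)$, the point $z-\Phi(V(z))$ lies within $\sigma/8+C\alpha$ of $x_-(t)$. For a small fixed $\alpha$ it belongs to $\mathcal R$. It is also at a tame distance from $x_-(\mathcal J)$. Thus $G$ is holomorphic and tame in both cases.

At real points,
$$G(x_+(t))=\Psi(t)\quad\text{in case (I)},\qquad G(x_+(t))=V(x_-(t)+\Psi(t))-V(x_-(t))\quad\text{in case (II)}.$$
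The real diameter of the first disc lies in $x_+(\mathcal J)$, where $|G|\le\Lambda^{CN}\eta$. By Lemma 2.1 and Cauchy's estimate, $G$ and $G'$ are negligible on $S$.

In case (I), this says that $\Psi$ and $\psi$ are negligible on $[t_0,t_1]$. In case (II), the choice of $\beta$ gives $|G|\ge0.9|\Psi|/v_-$, so $\Psi$ is negligible. The identity
$$v_+G'(x_+)=V'(x_-+\Psi)\,\psi-v_-\big(V'(x_-+\Psi)-V'(x_-)\big)$$
then shows that $\psi$ is negligible too.

It follows that $|\Psi(t_1)|<\beta$, and that each active $v_\pm(t_1)\le|\phi|+|\psi|<\Lambda_1$. Hence $t_1=t_2$. If $\rho$ is not small, this contradicts $|V|\le2$.

*3. Continuation to the negative axis.* Now let $\rho$ be small, so that $\psi$ is negligible on $[r/2,r]$. By (2.3) and Koebe's theorem, the active $v_\pm$ have tame continuations to the $r/8$-neighbourhood of the upper half-circle $|t|=r$.

The same is true of $\phi$. Near $-r$, the density of $\mu$ is a sum of terms $|\xi'|$, where the $\xi$ are real inverse branches with values in $(a,b)$. Each term extends with bounded distortion to $D(-r,r/2)$. If $n\ge0$ is the density at $-r$, then $n\le C\phi_\mu(r)$. In the integral defining $\phi_\mu$, replace the segment $|u+r|\le r/3$ by the lower half-circle. This continues $\phi_\mu$ from above to $D(-r,r/4)$, with bound $C\phi_\mu(r)$.

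The two-constants theorem now shows that $\psi(-r)$ is negligible. On the other hand, the Plemelj formula gives $\operatorname{Re}\phi(-r)=n$, because $\sqrt t\,\chi$ is imaginary on the negative axis.

No active $U_\pm(Kr)$ has degree two. Indeed, its only critical point would be real, with critical value in $D(r/K)$. It cannot be a maximum, since the real branch has reached $t=r$. It cannot be a minimum, since $Kr$ would then be harmonic.

Thus $U_+(Kr)$ has degree at least three, and Lemma 2.2 gives $\operatorname{Re}v_+(-r)\le-v_+(r)/4$. In case (II) we also have $\operatorname{Re}v_-(-r)\le n$. For degree at least three the left side is negative, and for degree one it is one of the terms of $n$. In both cases,
$$\operatorname{Re}\psi(-r)\le-v_+(r)/4 .$$
Since $1/v_+(r)$ is tame, this is a contradiction. ∎

### 2.3. Proof of Theorem 3

Let $A=e^{C_1N}$ be an integer, with $C_1$ large compared with the preceding constants, and let $M=A^5$. Suppose that the Taylor coefficients of $T$ at $0$ of orders $1,\dots,M$ are all at most $e^{-M}$ in modulus.

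**1. Harmonic wells.** Suppose that some harmonic radius is at least $20\rho_+$, and let $2\rho$ be the largest one. On $U_+(2\rho)$ write $V=X^2-d$ with $X$ univalent. Then $d=2\rho_+=2\rho_-\le\rho/5$. The inverse $x(X)$ is univalent for $|X|^2<1.8\rho$, and
$$T(t)=\int_{-1}^1x'\big(u\sqrt{t+d}\big)\frac{du}{\sqrt{1-u^2}} .$$

By Koebe's theorem, $v_\pm\asymp v$ on $\mathcal J$ and $|T|\le Cv\sqrt\rho$ on $D(\rho)$. Since $v\ge c$, we get $|T'|\le Cv\rho^{-1/2}e^{-M}$ on $[0,\rho/16]$. By (2.2), $|v_++v_--\phi_m|\le Cve^{-M}$ there. This contradicts Lemma 2.3(II) with $\Lambda=e^N$.

Thus no radius $\ge20\rho_+$ is harmonic. The same holds for $20\rho_-$, since $\rho_+=\rho_-$ whenever a harmonic radius exists.

**2. The interior of the well.** Let $m_0$ be the restriction of $m-m_+-m_-$ to $u<0$. Near $0$,
$$T=T_{m_+}+T_{m_-}+T_{m_0}.$$
By Koebe's theorem, $T_{m_\pm}$ is holomorphic and bounded by $Cv_\pm(0)\sqrt{\rho_\pm}$ on $D(\rho_\pm)$. Its coefficient of order $j\ge1$ is therefore at most $Cw_\pm(j)$, where
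$$w_\pm(j)=v_\pm(0)\rho_\pm^{1/2-j}\ge c .$$

The coefficient of order $j$ of $T_{m_0}$ has modulus $4^{-j}\binom{2j}{j}\int|u|^{-j-1/2}dm_0$. There is no cancellation in this integral. Our assumption therefore gives
$$\int|u|^{-j-1/2}\,dm_0\le Cj\max_\pm w_\pm(j),\qquad1\le j\le M .$$

The ratio $w_+/w_-$ is monotone in $j$. So one side dominates on the whole interval $[j_0,j_2]$, where $j_i=A^ij_0$ and $j_0$ is either $A$ or $A^3$. After a reflection we may assume that it is the side $+$.

Put $\rho=\rho_+$, and rescale so that $\rho=v=1$ and $R=e^{C_0N}$. Since $w_+\ge c$ in the old units, the coefficients of $T$ of orders $1,\dots,M$ are now at most $Ce^{-M}$. Moreover,
$$\int|u|^{-j-1/2}\,dm_0\le Cj,\qquad w_-(j)\le C\qquad(j_0\le j\le j_2).\tag{2.4}$$

We use two consequences of (2.4).

- **(a)** The part of $m_0$ in $|u|<1/4$ contributes at most $Cj_24^{-j_2/2}$ to each coefficient of order $1\le j\le j_2/2$. So does $m_-$ if $\rho_-<1/4$.
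- **(b)** For $R'>0$, the part of $m_0$ in $|u|\ge R'$ contributes at most $Cj_0R'^{\,j_0-j}$ to each coefficient of order $j\ge j_0$. So does $m_-$ if $\rho_-\ge R'$.

**3. Two active sides.** Suppose that
$$1/4\le\rho_-\le R,\qquad v_-(0)\ge e^{-3j_1}.\tag{2.5}$$
This is automatic if $\rho$ is not small. In that case $\rho_-\le R$, and $v_-(0)\ge e^{-CN}$ because $v\le C/\rho$ in the old units. Then $w_-(j_2)\le C$ forces $\rho_-\ge1/4$.

Let $\mu$ be $m$ with the part of $m_0$ in $|u|<1/4$ removed. Use (a) for the orders up to $j_2/2$, and (b) with $R'=1/4$ for the higher orders. This gives $|T_\mu'|\le e^{-cj_2}$ on $[0,1/16]$. By (2.2),
$$|v_++v_--\phi_\mu|\le e^{-cj_2}\quad\text{on }\mathcal J.$$
Also $v_-(0)\le CR^{j_0}$ by (2.4). Lemma 2.3(II) applies with $\Lambda=e^{4j_1}$ and gives $j_2\le e^{CN}j_1$. This contradicts the choice of $A$.

**4. One active side.** If (2.5) fails, then $\rho$ is small. Put
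$$\mu=m_++m_0|_{1/4\le|u|\le R}.$$
Let $T_{\rm reg}$ be the contribution of $m_0|_{|u|>R}$, together with $T_{m_-}$ if $\rho_->R$.

If $\rho_-\le R$, then either $\rho_-<1/4$ or $v_-(0)<e^{-3j_1}$. In both cases the coefficients of $T_{m_-}$ of orders $1,\dots,j_1$ are at most $e^{-j_1}$. Hence those of $T_\mu+T_{\rm reg}$ are at most $Ce^{-j_1}$. Using (b) for the higher orders, we obtain
$$|T_\mu'+T_{\rm reg}'|\le e^{-cj_1}\quad\text{on }[0,1/16].$$

The coefficient of $T_{\rm reg}$ of order $j$ is at most $Cj_0R^{j_0-j}$. For $j\ge j_0$ this is (b). For $1\le j<j_0$, the bound holds for $T_\mu$ by (2.4), and hence for $T_{\rm reg}$, because their sum is small. Similarly, $\phi_\mu(1/32)\le Cj_0R^{j_0}$.

Define $\chi$ by $\sqrt t\,\chi=-\mathcal AT_{\rm reg}'$. By (2.2),
$$v_+-\phi_\mu-\sqrt t\,\chi=\mathcal A(T_\mu'+T_{\rm reg}'),$$
which is at most $e^{-cj_1}$ on $\mathcal J$. Lemma 2.3(I) applies with $\Lambda=e^{CNj_0}$ and gives $j_1\le e^{CN}j_0$. This again contradicts the choice of $A$, and Theorem 3 is proved. ∎

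## 3. Construction of the comparison Hamiltonian

### 3.1. Two changes of variables

Let $\omega=p/q$ be in lowest terms, and put $x=\theta-\omega t$. Functions of $(\theta,t)\in\mathbb T^2$ become functions invariant under
$$(x,t)\mapsto(x+1,t),\qquad (x,t)\mapsto(x-\omega,t+1).$$
They are $q$-periodic in $t$. Those independent of $t$ are $1/q$-periodic in $x$. All functions and changes of variables in this section respect these symmetries. The changes of variables are real and symplectic, and they preserve $t$. Put
$$\mathcal V_{r,s}=\{|y|<r,\ |\operatorname{Im}x|<s,\ |\operatorname{Im}t|<s\}.$$

The first lemma is Neishtadt's averaging [N], in the form that we need.

**Lemma 3.1.** *Let $G(y,x)+R(y,x,t)$ be holomorphic on $\mathcal V_{r,s}$, with $|G|\le Ar^2$ and $|R|\le\varepsilon\le r^2$. Assume $qr\le c(s,A)$. There is a change of variables on $\mathcal V_{r/2,s/2}$, moving $y/r$ and $x$ by at most $Cq\varepsilon/r$, which transforms the Hamiltonian into*
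$$G+G_1(y,x)+R_1,\qquad|G_1|\le2\varepsilon,\qquad|R_1|\le\varepsilon e^{-c/(qr)} .$$

*Proof.* Let $\bar R$ be the time average of $R$, and put
$$\chi=\frac1q\int_0^qu\,(R-\bar R)(t+u)\,du.$$
Then $\partial_t\chi=R-\bar R$ and $|\chi|\le q\sup|R|$. The flow of $-\chi$ replaces $R$ by $\bar R$, up to Poisson brackets with $\chi$.

One such step, with a fixed loss of domain, leaves a remainder at most $Cqr\varepsilon$. Perform $n=\lfloor c/(qr)\rfloor$ further steps, each losing a fraction $1/(8n)$ of the domain. By Cauchy's estimates, the brackets with $G$ and with the first average multiply the current remainder by at most $Cnqr$. The other terms have total size at most $Cqr\varepsilon$, so their brackets multiply it by at most $C(nqr)^2$. For small $c$, each step divides the remainder by $e$. Summing the averages and the displacements completes the proof. ∎

**Lemma 3.2.** *Let $F(y,x)$ be holomorphic for $|y-y_0|<4\varrho$ and $|\operatorname{Im}x|<s$, with $|F-y|\le\alpha\varrho$ and $\alpha\le c(s)$. On the half domain there is a change of variables, moving $y/\varrho$ and $x$ by at most $C\alpha$, after which $F=F_1(J)$ depends only on the new action. Moreover, $|F_1-J|\le C\alpha\varrho$.*

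*Proof.* Solve $F(Y(x,e),x)=e$, and put $J(e)=\int_0^1Y\,dx$. The generating function $\int_0^xY(u,e(J))\,du$ differs from $Jx$ by a $1/q$-periodic function bounded by $C\alpha\varrho$. ∎

### 3.2. Covering by resonance zones

Consider a block of small size $\varepsilon$. We fix a small $\alpha=\alpha(s,\tau)>0$, subject to finitely many conditions below. Constants multiplying $\alpha$ do not depend on it.

As in [Lo], Dirichlet's theorem covers the block by at most $C\varepsilon^{-1/2}$ zones
$$|I-I_*|\le\tau\varepsilon^{1/4}/q,\qquad h'(I_*)=p/q,\qquad q\le\varepsilon^{-1/4}.$$
Put $y=I-I_*$ and $b=h''(I_*)$. In the variables $(y,x,t)$, the Hamiltonian is $\frac b2y^2(1+o(1))+f$, up to a constant.

*Shells.* Suppose that on $|y|<3\varrho$ the Hamiltonian has the form $G(y,x)+R$, with
$$G=\tfrac b2y^2+O(\alpha\varrho^2),\qquad |R|\le\varepsilon',\qquad \varrho\ge\varepsilon'^{\gamma/2},\qquad q\varrho\le C\varepsilon^{1/4}.$$
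Apply Lemma 3.2 to $F=\sqrt{2G/b}$ on small discs, and return to the angle $\theta$. This covers the shell $\varrho\le|y|\le2\varrho$ by boundedly many blocks of size $\varepsilon'$. Their parameters $s',\tau'$ depend only on $s,\tau$. Their frequencies differ from $p/q$ by an amount comparable to $\varrho$, so their order is at least $c/(q\varrho)\ge c\varepsilon^{-1/4}$.

Put $r_0=\sqrt{\varepsilon/\alpha}$. For $\varrho\ge r_0$, Lemma 3.1 with $r=6\varrho$ gives the required form, with $\varepsilon'=\exp(-c\varepsilon^{-1/4})$. Overlapping shells therefore cover the part $|y|\ge2r_0$ of the zone.

*The core.* Apply Lemma 3.1 with $r=10^4r_0$. The averaged Hamiltonian has a unique critical point $y^*(x)=O(\alpha r_0)$ in the variable $y$. After the shift $y\mapsto y+y^*(x)$, the Hamiltonian on $\mathcal V_{10^3r_0,s_1}$ is, up to a constant,
$$W(x)+\tfrac b2y^2B(y,x)+R,\qquad |B-1|\le C\alpha,\qquad|R|\le\varepsilon_1:=e^{-c/(q\sqrt\varepsilon)}.\tag{3.1}$$
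Here $s_1=s_1(s,\tau)$, the function $W$ has mean zero, and $|W|\le8\varepsilon$. Write $\|\cdot\|_\sigma$ for the supremum on $|\operatorname{Im}x|\le\sigma$, and put
$$\mu^2=\|W\|_{s_1/2},\qquad r_1=\mu/\sqrt\alpha<3r_0 .$$

If $\mu\le\varepsilon_1^{\gamma/2}$, we call the core *flat*. In that case apply Lemma 3.2 to $F=y\sqrt B$, and include $W$ in the perturbation. The whole core is then contained in a block of size $2\varepsilon_1^\gamma$. Its order is either $q$ or at least $c\varepsilon^{-1/4}$.

If the core is not flat, the shell construction applies to (3.1) for $r_1\le\varrho\le3r_0$, with $\varepsilon'=\varepsilon_1$. There remains only the *centre* $|y|\le2r_1$.

Altogether we have produced at most $C/\varepsilon$ new blocks. All have size at most $\exp(-c\varepsilon^{-1/4})$.

### 3.3. The growth index of the resonant potential

Assume that the core is not flat. Put $e^L=8\varepsilon/\mu^2$ and $\sigma=s_1/8$.

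Since $W$ has mean zero and period $1/q$, its Fourier series gives $\mu^2\le C\varepsilon e^{-\pi qs_1}$. The function $u\mapsto\log\|W\|_u$ is convex, so its slope on $[0,s_1/2]$ is at most $2L/s_1$. Consequently,
$$q\le C(1+L),\qquad \|W\|_0\ge\mu^2e^{-L}\ge\varepsilon_1^{1/4},\qquad \|W\|_{\sigma/q}\le e^{L/q}\|W\|_0 .\tag{3.2}$$

For large $q$, the last bound is sufficient. For bounded $q$ we use the doubling property of analytic families, an idea due to Fefferman and Narasimhan [FN].

**Lemma 3.3.** *Fix an analytic family and a fraction $p/q$. For small $\varepsilon$, every non-flat core at $p/q$ satisfies $\|W\|_\sigma\le C\|W\|_0$.*

*Proof.* We may assume from the outset that $s$ is so small that the period maps $P$ are jointly analytic on the strips used here. Near $I_*$, solve $\pi_\theta P^q(\theta,I)=\theta+p$ for $I=I^*(\theta)$. Put
$$w(\theta)=\pi_IP^q(\theta,I^*(\theta))-I^*(\theta).$$
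This function depends analytically on $(\lambda,\varepsilon)$, which ranges over a compact subanalytic set.

We claim that $\|w\|_{2\sigma}\le C\|w\|_0$. Both norms are subanalytic functions of the parameters. If the claim failed, curve selection would give an analytic arc of parameters along which their ratio tends to infinity. But along an arc with parameter $u$ we have $w=u^k(w_0+O(u))$ with $w_0\not\equiv0$, so the ratio is bounded. This proves the claim.

Now use the scaled action $Y=y/\sqrt\varepsilon$, and let $\Delta$ be the displacement of $P^q-(p,0)$. We have
$$\partial_Y\Delta_\theta=qb\sqrt\varepsilon\,(1+o(1)),\qquad \partial_Y\Delta_Y=O(\varepsilon).$$
Hence $\min_Y|\Delta(\theta,Y)|\asymp|w(\theta)|/\sqrt\varepsilon$.

Let $\Theta$ be the change of variables leading to (3.1), taken at $t=0$. It is uniformly bi-Lipschitz in the scaled variables, and it moves the angle by $O(\sqrt\varepsilon)$. Hamilton's equations for (3.1) give
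$$|\Delta(\Theta(x,Y))|\asymp\sqrt\varepsilon\,|Y|+|W'(x)|/\sqrt\varepsilon,$$
up to an error $O(\varepsilon_1/\sqrt\varepsilon)$.

Evaluate this first on the real curve $Y=0$, and then on the preimage of the graph $I=I^*(\theta)$, which is a graph over $x$. We obtain
$$\|w\|_0\le C(\|W'\|_0+\varepsilon_1),\qquad\|W'\|_\sigma\le C(\|w\|_{2\sigma}+\varepsilon_1).$$
Thus $\|W\|_\sigma\le C\|W'\|_0+C\varepsilon_1$. By Cauchy's estimate and convexity,
$$\|W'\|_0\le C\|W\|_{\sigma/2}\le C(\|W\|_0\|W\|_\sigma)^{1/2}.$$
Since $\varepsilon_1\le\|W\|_0$, the lemma follows. ∎

## 4. Persistence of tori in the resonance zones

### 4.1. Complex action–angle coordinates

The next lemma replaces the area–angle estimates of [LW]. It allows degenerate critical points near the level.

**Lemma 4.1.** *There is an absolute $C$ with the following property. Let $B\ge2$, and let $\Gamma\subset\{G=E_0\}$ be a closed real level curve of length at most $B$, on which $|\nabla G|\ge1/B$. Assume that $G$ is real holomorphic and bounded by $B$ in the complex $1/B$-neighbourhood of $\Gamma$.*

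*Then there are action–angle coordinates around $\Gamma$, holomorphic on a domain of widths $B^{-C}$ and taking values in that neighbourhood. The period $T$ is holomorphic on $D(E_0,B^{-C})$, where $B^{-C}\le|T|\le B^C$. Writing $G=h(J)$, we have $h'=1/T$ and $h''=-T'/T^3$.*

*Proof.* The unit tangent field of the level curves is holomorphic and bounded in a $B^{-C}$-neighbourhood of $\Gamma$. So the arclength parametrization $\Gamma(\ell)$ extends to $|\operatorname{Im}\ell|<B^{-C}$. For $|E-E_0|<B^{-C}$, solve
$$G\big(\Gamma(\ell)+u\nabla G(\Gamma(\ell))\big)=E$$
for $u$. The implicit function theorem shows that $(\ell,E)$ are coordinates near $\Gamma$.

With a suitable orientation, the area form is $a\,d\ell\wedge dE$, and $a=1/|\nabla G|$ on $\Gamma$. After increasing $C$, we have $B^{-C}\le\operatorname{Re}a\le|a|\le B^C$ on the complex domain. Put
$$T=\oint a\,d\ell,\qquad J=\int_{E_0}^ET,\qquad\varphi=\frac1T\int_0^\ell a\,d\ell .$$
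The coordinates $(\varphi,J)$ are symplectic. Cauchy's estimates and the inverse function theorem give the stated widths. ∎

### 4.2. The measure of the non-torus set in a centre

**Proposition 4.2.** *There is $q_0=q_0(s,\tau)$ such that, for $q\ge q_0$, the non-torus set in the centre of a non-flat core has measure at most $e^{-c/\sqrt\varepsilon}$. In an analytic family this also holds for $q<q_0$.*

*Proof.* *1. Comparison at the scale of the island.* On the strip of width $s_1/2$, apply Lemma 3.1 to (3.1) with $r=100r_1$. Shift the critical point in $y$ to zero again. The Hamiltonian keeps the form (3.1), with $W$ replaced by $W_2=W+O(\varepsilon_1)$ and with remainder at most
$$\delta=e^{-c/(q\mu)} .$$

Put $a_0=\|W_2\|_{\sigma/q}$, $X=qx$ and $\eta=y\sqrt{|b|B/(2a_0)}$. The autonomous part becomes
$$\pm a_0\big(\eta^2+V(X)\big),$$
where $V$ is $1$-periodic and $|V|\le1$ for $|\operatorname{Im}X|\le\sigma$.

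By (3.2), $\frac12\mu^2e^{-L}\le a_0\le2\mu^2$ and $\operatorname{osc}V\ge e^{-N}$, with $N=L/q+2$. For bounded $q$ in an analytic family, Lemma 3.3 allows us to take $N$ bounded instead.

Up to a constant factor, the area form is $g\,dX\wedge d\eta$, where
$$|g-1|\le C\alpha\quad\text{for }|\eta|<R_0,\qquad c/\sqrt\alpha\le R_0\le Ce^{L/2}.$$
The level curves through the centre lie in $|\eta|<R_0/2$.

*2. The twist.* Let $T(E)$ be the period on a curve $\eta^2+V=E$. On a rotating curve,
$$T'(E)=-\frac14\int_0^1\frac{g-\eta g_\eta}{(E-V)^{3/2}}\,dX ,$$
so $|T'|\ge cR_0^{-3}$.

For a librating curve, we may assume that the well lies in $[0,2]$. Write the even part of $g$ in $\eta$ as $\sum_jg_j(X)\eta^{2j}$. Then $|g_0-1|\le C\alpha$ and $|g_j|\le C\alpha R_0^{-2j}$ for $j\ge1$. The period is
$$T=\sum_j\int g_j\,(E-V)^{j-1/2}\,dX,$$
with integration over the well.

Let $\mathcal Ku=V'\int_0^Xu$. For $j\ge1$, integration by parts gives
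$$\int u\,(E-V)^{j-1/2}\,dX=(j-\tfrac12)\int(\mathcal Ku)\,(E-V)^{j-3/2}\,dX.$$
Therefore
$$T(E)=\int\frac{\tilde g(X)\,dX}{\sqrt{E-V(X)}},\qquad\tilde g=\sum_{j\ge0}\Big(\prod_{i=1}^j(i-\tfrac12)\Big)\mathcal K^jg_j .$$

On the rectangle $|\operatorname{Re}X|<6$, $|\operatorname{Im}X|<\sigma/2$, we have $\|\mathcal K^j\|\le C^j/j!$. For small $\alpha$, the series converges and $|\tilde g-1|\le C\alpha$. In the coordinate $\int_0^X\tilde g$, the function $T$ is exactly the period function of a potential well.

This potential satisfies the hypotheses of Theorem 3 on $[-2,4]$, with width $\sigma/4$. Its critical points on both sides of the well come from the periodicity of $V$. Thus, at every regular librating level,
$$\max_{1\le j\le M}|T^{(j)}(E)|\ge e^{-M},\qquad M=e^{C_2N},\qquad C_2=C_2(s,\tau).\tag{4.1}$$

*3. The deciding estimate.* Choose $q_0\ge16C_2$. In both cases of the proposition, $M\le Ce^{L/16}$. On the other hand, (3.2) gives
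$$\log(1/\delta)\ge c\,e^{L/4}/\sqrt\varepsilon.$$
Put $\kappa=\delta^{1/(C_3M^2)}$, where $C_3$ is fixed at the end of the proof. Then
$$\log(1/\kappa)\ge c\,e^{L/8}/\sqrt\varepsilon .\tag{4.2}$$
For small $\varepsilon$, each of $e^M$, $q$, $R_0$, $1/a_0$ and $1/\mu$ is at most $1/\kappa$. All the rescalings above therefore cost fixed powers of $\kappa$.

*4. Removal of levels.* The function $V$ has at most $CN$ critical values in $|\operatorname{Im}X|\le\sigma/2$. Remove the real energies within $2\kappa$ of these values. The corresponding area is at most $CN\sqrt\kappa$. The remaining curves form at most $CN^2$ one-parameter families.

On these curves, the gradient of $\eta^2+V$ is at least $c\kappa$. This is clear where $\eta^2\ge\kappa$. Elsewhere, $V(X)$ is at distance at least $\kappa$ from the critical values. By (2.1), applied at this energy, the inverse branch of $V$ is holomorphic and bounded on a disc of radius $\kappa$. Cauchy's estimate gives $|V'(X)|\ge c\kappa$.

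The curves have length at most $CN$. By Lemma 4.1, $T$ is holomorphic and bounded by $\kappa^{-C}$ on discs of radius $\kappa^C$ about the remaining energies.

By (4.1) and Cauchy's estimate, each librating family is covered by $\kappa^{-CM}$ energy intervals, on each of which $|T^{(j)}|\ge\kappa/2$ for some $1\le j\le M$. Let $\beta<\kappa/2$. On such an interval, the set $\{|T'|\le\beta\}$ is empty if $j=1$. For $j\ge2$, the usual divided-difference estimate bounds its measure by $CM(2\beta/\kappa)^{1/M}$.

Take $\beta=\kappa^{C_4M^2}$ with $C_4$ large. Since the area element is $T\,dE$, the levels with $|T'|\le\beta$ occupy area at most $\kappa$. Remove them as well. Rotating levels already satisfy $|T'|>\beta$.

*5. Persistence.* Pass to the $q$-fold cover $x\in\mathbb T$, $t\in\mathbb R/q\mathbb Z$. A KAM torus in this cover projects onto a KAM torus.

Around each remaining level, Lemma 4.1 gives action–angle coordinates. In them, after rescaling the time by $q$, Corollary A.2 applies with $B=\kappa^{-CM^2}$ and a perturbation at most $q\delta$. At most $B^C$ such annuli cover the remaining levels. Their non-torus sets have total measure at most
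$$\kappa^{-CM^2}\sqrt\delta\le\kappa,$$
provided that $C_3$ is large. Together with step 4 and (4.2), this proves the proposition. ∎

### 4.3. Proof of Theorem 4

By Section 3.2 and Proposition 4.2,
$$\mathfrak m\le e^{-c/\sqrt\varepsilon}+C\varepsilon^{-1}\max\mathfrak m' ,\tag{4.3}$$
where $\mathfrak m'$ runs over the new blocks.

Suppose that a new block has order less than $q_0(s',\tau')$. Then it comes from a flat core with $q<q_0(s',\tau')$. Its size is at most $e^{-c/\sqrt\varepsilon}$, and (1.1) gives $\mathfrak m'\le e^{-c/\sqrt\varepsilon}$.

Every other new block has order at least $q_0(s',\tau')$ and size $\varepsilon'\le\exp(-c\varepsilon^{-1/4})$. Apply (4.3) to it, and apply (1.1) to the blocks of the next generation. This gives
$$\mathfrak m'\le\exp(-c\,\varepsilon'^{-1/4})\le e^{-1/\sqrt\varepsilon}.$$
Substituting in (4.3) proves the theorem. ∎

### 4.4. Proof of Theorems 1 and 2

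**1. Nearly integrable systems.** The determinant condition implies $h'\ne0$. Cover $D$ by finitely many small sets, on each of which, after relabelling, $\partial_{I_2}h\ne0$. Solve $H=E$ in the form
$$I_2=-K(I_1,\theta_1,\theta_2;E,\varepsilon).$$
With $\theta_2$ as time, $K$ generates the motion on the level $E$. The determinant condition says that $\partial_{I_1}^2K\ne0$ at $\varepsilon=0$. After multiplying $\varepsilon$ by a constant, we obtain an analytic family of blocks with $\lambda=E$.

A KAM torus of $K$ is a KAM torus of $H$, because an analytic time change of a Diophantine linear flow is analytically linearizable. Theorem 4 and integration over $E$ prove the first assertion of Theorem 1.

For maps, Proposition A.3 provides blocks whose period maps are $F_\varepsilon$. They form an analytic family in our sense, and their KAM tori meet $\{t=0\}$ in KAM circles. This proves the second assertion.

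**2. A local criterion.** Consider real exact symplectic maps
$$F_\lambda(\theta,I)=(\theta+\omega+\lambda v(I),I)+o(\lambda)$$
on a fixed complex neighbourhood of a compact annulus, with $v'\ne0$. Assume either that $\omega$ is Diophantine, or that $\omega=0$ and $v\ne0$. We claim that the non-torus set in the annulus has area at most
$$\exp(-\exp(c\lambda^{-a})),\tag{4.4}$$
for some $a>0$, and that $a=1$ when $\omega=0$.

By Proposition A.3, $F_\lambda$ is the period map of a Hamiltonian $\omega I+O(\lambda)$. Work on a small fixed disc in $I$. We may multiply the action and the Hamiltonian by the same number $r$ before applying Lemma 3.1.

If $\omega$ is Diophantine, choose a convergent $p/q$ with $c\lambda^{-a}\le q\le\lambda^{-1/3}$. Apply Lemma 3.1 with $r\asymp q^{-2}$ and $G=(\omega-p/q)y$. The remainder is $O(e^{-cq})$. The averaged term is $1/q$-periodic in $x$, so it equals its mean up to $O(e^{-cq})$. In the original scale we obtain
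$$\omega I+g(I)+O(e^{-c\lambda^{-a}}),\qquad g=O(\lambda),\tag{4.5}$$
by a change of variables tending to the identity. Comparing the $\lfloor1/\lambda\rfloor$-th iterates gives $g'/\lambda\to v$ at real points. By Vitali's theorem, this also holds on smaller complex discs.

If $\omega=0$, apply Lemma 3.1 with $q=1$ and $r\asymp\lambda$. Up to $O(e^{-c/\lambda})$, the result is autonomous. Its vector field, divided by $\lambda$, tends to $(v,0)$. Since $v\neq0$, Lemma 3.2 brings it to the form (4.5), with $a=1$ and $g'/\lambda\to v$.

Now multiply the action and the Hamiltonian in (4.5) by $\lambda$. We obtain a block with fixed $s,\tau$, radius comparable to $\lambda$, and size $\exp(-c\lambda^{-a})$. Its frequencies tend to $\omega$, and they are nonzero when $\omega=0$. Its order therefore tends to infinity. Theorem 4 gives (4.4).

**3. Elliptic points.** If the Birkhoff normal form is linear, Proposition A.4 shows that a punctured neighbourhood of the point is filled by KAM circles.

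Otherwise, normalize the map up to its first nonzero Birkhoff coefficient $b$. In symplectic polar coordinates, its leading part is $(\theta+\omega+bI^k,I)$. Rescale the annulus $\varrho\le I\le2\varrho$ to unit size. Step 2 applies with $\lambda=\varrho^k$ and $v(I)=bI^k$. Summing (4.4) over dyadic $\varrho\le Cr^2$ proves Theorem 2(i).

**4. Billiards.** In Lazutkin's coordinates [La], the billiard map is analytic up to $y=0$ and has the form
$$(\theta,y)\mapsto\big(\theta+y+O(y^3),\ y+O(y^4)\big).$$
Here $y$ is comparable to the incidence angle, and the invariant area is a constant multiple of $d\theta\wedge d(y^2)$. Put $y^2=\lambda^2I$ with $1\le I\le4$. Step 2 applies with $\omega=0$ and $v(I)=\sqrt I$. Summing over dyadic $\lambda\le Cr$ proves Theorem 2(ii). ∎

## 5. AI declaration

This note was written by an AI system (Claude). It has not been refereed.

## Appendix A. Results from [BC1], [KP] and [R]

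### A.1. The measure of primary tori

The following is [BC1, Theorem 1] for two degrees of freedom and Diophantine exponent $2$. We use the bound on the inverse frequency map given there.

**Proposition A.1.** *Let $D\subset\mathbb R^2$ be bounded. Let $h(p)+f(p,\theta)$ be real holomorphic on the $r_0$-neighbourhood of $D$ times the strip of width $s\le1$. Put*
$$M=\sup\|h''\|,\qquad \mu=M^{-2}\inf_D|\det h''|,\qquad \epsilon=\frac{\sup|f|}{Mr_0^2}.$$
*There is an absolute $c>0$ such that, if $\mu>0$ and $\epsilon\le c\mu^8s^{12}$, the non-torus set in $D\times\mathbb T^2$ has measure at most*
$$c^{-1}\max(r_0,\operatorname{diam}D)^2\,\mu^{-7}s^{-9}\sqrt\epsilon .$$

**Corollary A.2.** *There is an absolute $\nu\ge2$ with the following property. Let $B\ge2$ and $1/B\le\varrho\le1$. Let $h(I)+f(I,\theta,t)$ be real holomorphic for $|I-I_0|<2\varrho$ and $|\operatorname{Im}\theta|,|\operatorname{Im}t|<1/B$. Assume that*
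$$|h'|,\ |h''|,\ |h''|^{-1}\le B,\qquad |f|\le\delta\le B^{-\nu}.$$
*Then the non-torus set in $|I-I_0|\le\varrho$ has measure at most $B^\nu\sqrt\delta$.*

*Proof.* Cover the interval by discs of radius $1/(4B)$, and normalize $h$ to vanish at the centre of each. Let $A$ be conjugate to $t$, and apply Proposition A.1 to $\exp(A+h+f)$. The Hessian determinant of its integrable part is $e^{2(A+h)}h''$, so all the constants are powers of $B$. Its KAM tori project onto KAM tori of $h+f$. Integrate over $A$. ∎

### A.2. Analytic suspension

**Proposition A.3** ([KP]). *Let $F_0$ be the time-one map of a real analytic $h(I)$. Let $F_\varepsilon$ be real exact symplectic maps which are $O(\varepsilon)$-close to $F_0$ on a fixed complex neighbourhood of a compact annulus. For small $\varepsilon$, the map $F_\varepsilon$ is, on that annulus, the time-one map of a real analytic Hamiltonian $h(I)+f_\varepsilon(I,\theta,t)$ which is $1$-periodic in $t$. Moreover, $f_\varepsilon=O(\varepsilon)$ on a complex neighbourhood independent of $\varepsilon$.*

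### A.3. Linear normal forms

**Proposition A.4** ([R]). *An analytic area-preserving map with a Diophantine elliptic fixed point and a linear Birkhoff normal form is analytically conjugate to a rotation near that point.*
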